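\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{On the width and position of the interface\\ of mutually catalytic and symbiotic branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider one-dimensional symbiotic branching with correlation $\rho\in(-1,1)$, started from complementary Heaviside functions. We prove that the width of the interface between the two populations is tight in time. This extends a result of Mueller and Tribe for the stepping stone model ($\rho=-1$), and includes mutually catalytic branching ($\rho=0$). The position of the interface, divided by $\sqrt t$, converges to an explicit law, and the rescaled model converges to a limit with a one-point interface. Such a limit was previously known only for $\rho<0$. The proof follows the edge through a sequence of scales and uses the spatial derivative of its conditional distribution function.
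\end{abstract}

\section{Introduction and Statement of Results}

Let $(u_t,v_t)$ be the symbiotic branching model on the line with branching rate $\gamma>0$, that is, the non-negative solution of
\begin{equation}\label{SPDE}
\frac{\partial u}{\partial t}=\frac12\frac{\partial^2u}{\partial x^2}+\sqrt{\gamma uv}\,\dot W^1,\qquad
\frac{\partial v}{\partial t}=\frac12\frac{\partial^2v}{\partial x^2}+\sqrt{\gamma uv}\,\dot W^2,
\end{equation}
where $\dot W^1,\dot W^2$ are space-time white noises with correlation $\rho$. Each population branches at a rate proportional to the density of the other. The case $\rho=0$ is the mutually catalytic model of Dawson and Perkins \cite{DP}, and the general model is due to Etheridge and Fleischmann \cite{EF}. In the theorems of this section the initial condition is
\begin{equation}\label{Heav}
u_0=1_{(-\infty,0)},\qquad v_0=1_{[0,\infty)}.
\end{equation}
The upper edge of the first population and the lower edge of the second are
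\[
R_t=\sup\{x:u_t(x)>0\},\qquad L_t=\inf\{x:v_t(x)>0\}.
\]
The two types can coexist only in $[L_t,R_t]$, which we call the interface.

If $\rho=-1$, then $u+v=1$ and $u$ solves the heat equation with Wright--Fisher noise. In that case Tribe \cite{T} showed that the rescaled interface converges to a Brownian motion, and Mueller and Tribe \cite{MT} showed that its width is stochastically bounded. The interface problem for \eqref{SPDE} is to decide how much of this picture remains true when $\rho>-1$.

It was proved in \cite{EF} that the interface is compact and spreads at most linearly in time. Blath, D\"oring and Etheridge \cite{BDE} improved the bound to $\sqrt{t\log t}$ for $\rho$ very close to $-1$. Blath, Hammer and Ortgiese \cite{BHO} constructed a diffusive scaling limit for $\rho<0$, and Hammer and Ortgiese \cite{HO} showed that this limit has a one-point interface. For $\rho<-1/\sqrt2$, \cite{BHO} also bounds the width of an approximate interface, defined by discarding a fixed amount of the overlap $u_tv_t$ at each end. To our knowledge, tightness of the actual width has not been proved for any $\rho>-1$. For $\rho\ge0$, we know of no improvement on the linear bound and no construction of the scaling limit.

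There are two obstacles. First, the earlier arguments rely on moment bounds which are uniform in time, and for $\rho\ge0$ even the second moments are unbounded. Second, once $\rho>-1$ the density near the interface need not be of order one, so a bound on the amount of overlap does not locate the edges. Nor is a comparison principle available.

From now on $\rho\in(-1,1)$ is fixed. Unless we say otherwise, $c$ and $C$ are positive constants which depend only on $\rho$. Our main result is the following.

\begin{theorem}\label{thm_width}
For all $t\ge\gamma^{-2}$ we have $L_t\le R_t$ a.s., and
\[
P(R_t-L_t>y)\le C(\gamma y)^{-c}\quad\text{for all }y>0.
\]
\end{theorem}

The position of the interface can then be identified. Let $\Phi$ be the standard normal distribution function, and set
\[
\alpha=\arccos(-\rho)\in(0,\pi),\qquad F(x)=\frac1\alpha\arg\bigl(\Phi(-x)+e^{i\alpha}\Phi(x)\bigr).
\]
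For mutually catalytic branching this is $F(x)=\frac2\pi\arctan(\Phi(x)/\Phi(-x))$. As $\rho\downarrow-1$, $F$ tends to $\Phi$, in agreement with \cite{T}.

\begin{theorem}\label{thm_law}
For all $t>0$ and $x\in\R$,
\begin{equation}\label{sandwich}
P(R_t\le x\sqrt t)\le F(x)\le P(L_t\le x\sqrt t).
\end{equation}
As $t\to\infty$, $t^{-1/2}(L_t,R_t)$ converges in law to $(I,I)$, where $I$ has distribution function $F$.
\end{theorem}

The next result improves the propagation bounds of \cite{EF} and \cite{BDE}.

\begin{theorem}\label{thm_speed}
For all $T\ge\gamma^{-2}$ and $x\ge0$,
\[
P\Bigl(\sup_{T/2\le t\le T}\max(R_t,-L_t)>x\sqrt T\Bigr)\le Ce^{-cx^2}.
\]
In particular, $\limsup_{t\to\infty}\max(R_t,-L_t)/\sqrt{t\log\log t}\le C$ a.s.
\end{theorem}

Finally we obtain the scaling limit of the whole process. Regard $u^n_t(x)=u_{nt}(\sqrt nx)$ and $v^n_t(x)=v_{nt}(\sqrt nx)$ as Radon measures, with the vague topology. Put $L^n_t=L_{nt}/\sqrt n$ and $R^n_t=R_{nt}/\sqrt n$. On paths we use convergence in Lebesgue measure on bounded time intervals, as in Meyer and Zheng \cite{MZ}.

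\begin{theorem}\label{thm_limit}
As $n\to\infty$, $(u^n,v^n,L^n,R^n)$ converges in law to a process $(\mu,\nu,I,I)$ whose law does not depend on $\gamma$. Almost surely, for almost every $t$, the supports of $\mu_t$ and $\nu_t$ are $(-\infty,I_t]$ and $[I_t,\infty)$.
\end{theorem}

We have not tried to optimize the exponent in Theorem~\ref{thm_width}, and the value given by the proof is very small. The degenerate case $\rho=1$ is not treated.

We take the idea of differentiating the law of the edge from Hughes and Perkins \cite{HP}, who met a similar lack of monotonicity in the boundary of the zero set of super-Brownian motion. They study the upper edge of the support at time $t$ by conditioning at a sequence of times increasing to $t$, recentring near the edge each time. This requires a bound on the mass near the edge that is valid at every scale. They obtain it from a symmetry: the spatial derivative of the function $G$ which determines the law of the edge gives the lead eigenfunction of the linearized equation (Propositions~1.5 and 3.5 of \cite{HP}).

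The model \eqref{SPDE} has no log-Laplace equation, but there is a substitute for $G$. Let $S_\tau$ be the Brownian semigroup and $p_\tau$ its kernel. For $s<t$, put $\tau=t-s$, $M=S_\tau u_s$ and $N=S_\tau v_s$. Then
\[
F_s(x)=\alpha^{-1}\arg\bigl(M(x)+e^{i\alpha}N(x)\bigr)
\]
is a bounded martingale in $s$, which lies between the conditional distribution functions of $R_t$ and $L_t$. Its spatial derivative is a positive multiple of $MN'-NM'$, and
\begin{equation}\label{wronskian}
\int(MN'-NM')\,dx=\iint\frac{y-x}{\tau}\,p_{2\tau}(x-y)\,u_s(x)v_s(y)\,dx\,dy.
\end{equation}
The negative contribution to \eqref{wronskian} comes from inversions, that is, from mass of $u$ lying to the right of mass of $v$. The kernel solves the heat equation and vanishes on the diagonal. As a result $\rho$ disappears from the equation for this negative contribution, whose drift is $1/\gamma$ times a weighted quadratic variation (Proposition~\ref{prop_inv}). That quadratic variation is bounded in probability uniformly in $\gamma$, even when its mean is not.

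It follows that at each scale the two types are almost ordered. A local extinction estimate (Proposition~\ref{prop_ext}) makes the ordering exact outside a short interval. This reduces the inversions by enough to repeat the argument at a smaller scale, after recentring at the interface and renormalizing the density.

Several ingredients have earlier sources. Counting inversions goes back to Cox and Durrett \cite{CD} and to \cite{T,MT}, and related quadratic functionals are used in \cite{BHO}. The planar Brownian motion behind $F_s$ appears in \cite{DP} and \cite{BDE}. Our extinction estimate is an iteration in the spirit of Krylov \cite{K}. The proof of Theorem~\ref{thm_limit} uses the duality function of Mytnik \cite{My}, in the form given in \cite{EF}.

Section~\ref{sec_prelim} collects some martingale estimates. Section~\ref{sec_ext} proves the local extinction estimate and Theorem~\ref{thm_speed}, and Section~\ref{sec_inv} proves the bound on inversions. Theorems~\ref{thm_width} and \ref{thm_law} are proved in Section~\ref{sec_main}, and Theorem~\ref{thm_limit} in Section~\ref{sec_limit}.

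\section{Some Preliminaries}\label{sec_prelim}

\subsection{Basic Properties of Symbiotic Branching}

Let $\cB$ be the set of non-negative Borel functions $f$ on $\R$ such that $e^{-\lambda|x|}f(x)$ is bounded for every $\lambda>0$. We write $\la f,g\ra=\int fg\,dx$, and use square brackets for quadratic variation. The following is proved in \cite{EF}; see \cite{DP,My} for $\rho=0$.

\medskip
\noindent\textbf{Theorem A.} \emph{If $u_0,v_0\in\cB$, then \eqref{SPDE} has a $\cB^2$-valued solution which is jointly continuous on $(0,\infty)\times\R$. It is unique in law and Markov. For $t>0$ and $x\in\R$,
\begin{equation}\label{mild}
u_t(x)=S_tu_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)\sqrt{\gamma u_s(y)v_s(y)}\,W^1(ds,dy)\quad\text{a.s.},
\end{equation}
and similarly for $v$.}
\medskip

Since $\sqrt{uv}\le u+v$, the Burkholder and Gronwall inequalities show, as in \cite{S}, that every moment of $u_t(x)+v_t(x)$ grows more slowly than any exponential in $x$, locally uniformly in $t$. If $u_0$ vanishes on a right half-line, then
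\[
E\,u_t(x)^q\le (S_tu_0(x))^{1/2}\bigl(E\,u_t(x)^{2q-1}\bigr)^{1/2},\qquad q\ge1,
\]
shows that all moments of $u_t(x)$ have Gaussian decay as $x\to+\infty$. The symmetric statement holds for $v$. These moment bounds depend on $\gamma$, and we use them only to justify calculations at fixed $\gamma$.

The model has the following scaling property. For $s\ge0$, $y\in\R$ and $\ell,A>0$,
\begin{equation}\label{scaling}
(t,x)\mapsto A^{-1}(u,v)(s+\ell^2t,\,y+\ell x)\quad\text{solves \eqref{SPDE} with rate }\gamma\ell.
\end{equation}
By the Markov property we may use this conditionally on $\cF_s$, with $y$ and $A$ measurable with respect to $\cF_s$. The equation is also invariant under $x\mapsto-x$ and under the exchange of $u$ and $v$.

Define the collision measure by
\[
\Lambda(ds,dx)=\gamma u_s(x)v_s(x)\,ds\,dx.
\]
Let $f\ge0$ be bounded with exponential decay. By \eqref{mild}, the processes
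\begin{equation}\label{MN}
M_s=\la u_s,S_{t-s}f\ra,\qquad N_s=\la v_s,S_{t-s}f\ra,\qquad 0\le s\le t,
\end{equation}
are non-negative continuous martingales with $[M]_s=\int_0^s\!\int(S_{t-r}f)^2\,\Lambda(dr,dx)$ and
\begin{equation}\label{brackets}
[N]=[M],\qquad [M,N]=\rho[M].
\end{equation}
If $u_0$ vanishes on a right half-line, the assertions about $M$ do not require $f$ to decay at $+\infty$.

\begin{lemma}\label{lem_tail}
Let $\phi(x)=e^{-|x|}$, or let $\phi(x)=e^x\wedge1$ and suppose that $u_0$ vanishes on a right half-line. Then for $b>0$,
\[
P\Bigl(\sup_{s\le1}\la u_s,\phi\ra\ge b\ \text{ or }\ \int_0^1\!\!\int\phi^2\,d\Lambda\ge b^2\Bigr)\le C\la u_0,\phi\ra/b.
\]
\end{lemma}

\begin{proof}
As $\log\phi$ is $1$-Lipschitz, $c\phi\le S_\tau\phi\le C\phi$ for $\tau\le1$. Take $f=\phi$ and $t=1$ in \eqref{MN}. It is enough to bound the probability that $\sup M\ge b$ or $[M]_1\ge b^2$, and we may assume $M_0<b$. If $\sigma$ is the hitting time of $b$ by $M$, then $P(\sigma\le1)\le M_0/b$ and $E[M]_{\sigma\wedge1}\le EM_{\sigma\wedge1}^2\le bM_0$. Now apply Markov's inequality.
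\end{proof}

\subsection{A Planar Martingale}

Fix $q\in(1,2)$ with $q\alpha<\pi$.

\begin{lemma}\label{lem_cone}
Let $M,N$ be non-negative continuous martingales satisfying \eqref{brackets}, with deterministic initial values and $m=M_0+N_0>0$. Put $z=M+e^{i\alpha}N$.\\
(a) Almost surely $z$ never vanishes, and $\arg z\in[0,\alpha]$ is a martingale.\\
(b) For $\eps\in(0,1)$, $P(M_t+N_t\notin[\eps m,m/\eps])\le C\eps$.\\
(c) $EM_t^q\le CM_0m^{q-1}$, and similarly for $N$.
\end{lemma}

\begin{proof}
Since $\cos\alpha=-\rho$, we have $[z,z]=(1+2\rho e^{i\alpha}+e^{2i\alpha})[M]=0$. So $z$ is a time-changed planar Brownian motion. It does not hit $0$, and harmonic functions of $z$ are local martingales. This proves (a).

In the cone $0\le\arg z\le\alpha$ we have $\cos(\alpha/2)(M+N)\le|z|\le M+N$. The positive local martingale $\mathrm{Re}(e^{i\alpha/2}/z)$ lies between $\cos(\alpha/2)/|z|$ and $1/|z|$. Hence $E(M_t+N_t)^{-1}\le C/m$. Also $E(M_t+N_t)=m$, so (b) follows from Markov's inequality.

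For (c), note that $M=|z|\sin(\alpha-\arg z)/\sin\alpha$. The non-negative local martingale $|z|^q\sin(q(\alpha-\arg z))$ is therefore comparable to $M|z|^{q-1}$, which is at least $cM^q$.
\end{proof}

By (b), for $t>0$ the total mass $\int_J(u_t+v_t)$ of a bounded interval $J$ is within a factor $1/\eps$ of its mean, except with probability $C\eps$. This holds uniformly in $J$, $t$ and $\gamma$.

\section{Local Extinction}\label{sec_ext}

A \emph{box} is a triple $(s,y,\ell)$ with $s\ge0$, $y\in\R$ and $\ell>0$. Its \emph{target} is the set $[s+\ell^2/2,s+\ell^2]\times[y-\ell,y+\ell]$. We say that the box is \emph{$\eta$-thin} if $\int_{y-\ell}^{y+\ell}v_s>0$ and
\[
\int u_s(x)e^{-|x-y|/\ell}\,dx\le\eta\int_{y-\ell}^{y+\ell}v_s(x)\,dx.
\]

\begin{proposition}\label{prop_ext}
Let $0<\eta\le1$ and let $(s,y,\ell)$ be a box with $\gamma\ell\ge\eta^{1/10}$. The probability that the box is $\eta$-thin and $u$ does not vanish identically on its target is at most $C\eta^{1/20}$.
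\end{proposition}

The bound is uniform in large $\gamma$, although for large $\gamma$ a small amount of $u$ can create holes in $v$, where it is protected from branching. The next lemma deals with the holes through an $L^2$ estimate.

\begin{lemma}\label{lem_step}
There is an $\eta_*>0$ with the following property. Suppose that $\eta\le\eta_*$, $\gamma\ge\eta^{1/10}$, and $(0,0,1)$ is $\eta$-thin. Put $\theta=\eta^{1/200}$. If $t\in[1/4,1]$ and $|y|\le1$, then $(t,y,\theta)$ is $\eta^{3/2}$-thin with probability at least $1-C\eta^{1/10}$.
\end{lemma}

\begin{proof}
By \eqref{scaling} we may assume that $\int_{-1}^1v_0=1$ and $\la u_0,\phi\ra\le\eta$, where $\phi=e^{-|x|}$. Put $b=\eta^{9/10}$, and let $\sigma$ be the first time $s$ at which $\int_0^s\!\int\phi^2\,d\Lambda=b^2$. By Lemma~\ref{lem_tail},
\begin{equation}\label{sigma}
P(\sigma\le1)\le C\eta^{1/10}.
\end{equation}
Let $\xi^u_s(x)$ and $\xi^v_s(x)$ be the stochastic integrals in \eqref{mild} for $u_s(x)$ and $v_s(x)$, with the noise stopped at $\sigma$. Since $\int_0^1\!\int_{-3}^3p_\tau(x-x')^2\,dx\,d\tau\le C\phi(x')^2$, the It\^o isometry gives
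\begin{equation}\label{xiL2}
E\int_0^1\!\!\int_{-3}^3\bigl((\xi^u_s)^2+(\xi^v_s)^2\bigr)\,dx\,ds\le Cb^2.
\end{equation}

On $[1/8,1]\times[-3,3]$ we have $S_sv_0\ge c_0$ for an absolute constant $c_0>0$, and $S_su_0\le C\eta\le1$. Take a point $(s,x)$ of this rectangle with $s\le\sigma$. If $v_s(x)\ge c_0/2$, then $u\le2uv/c_0$. Otherwise $|\xi^v|\ge c_0/2$, and so
\[
u\le1+|\xi^u|\le4c_0^{-2}(\xi^v)^2+2c_0^{-1}|\xi^u\xi^v|.
\]
In both cases $u\le C(uv+(\xi^u)^2+(\xi^v)^2)$. Moreover $\int_0^\sigma\!\int_{-3}^3uv\le Cb^2/\gamma$ by the definition of $\sigma$. With \eqref{xiL2} this yields
\begin{equation}\label{gain}
E\int_{1/8}^1\!\int_{-3}^31_{\{s\le\sigma\}}u_s(x)\,dx\,ds\le Cb^2(1+\gamma^{-1})\le C\eta^{17/10}.
\end{equation}

Let $\psi(x)=e^{-|x-y|/\theta}$. Then $\psi\le1_{[-3,3]}+Ce^{-1/\theta}\phi$. For $s\in[t-\theta^2,t]\subset[1/8,1]$ we have $S_{t-s}\psi\le C\psi$, so conditioning on $\cF_s$ gives
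\[
E(\la u_t,\psi\ra;\sigma>1)\le CE(\la u_s,\psi\ra;\sigma\ge s).
\]
Average over these $s$, and use \eqref{gain} and $E\la u_s,\phi\ra\le C\eta$. The left side is then at most $C\theta^{-2}\eta^{17/10}$. Hence
\begin{equation}\label{usmall}
P\bigl(\la u_t,\psi\ra>c_0\theta\eta^{3/2},\ \sigma>1\bigr)\le C\theta^{-3}\eta^{1/5}\le C\eta^{1/10}.
\end{equation}

Finally, $S_\tau1_{[y-\theta,y+\theta]}\le C\phi$ for $\tau\le1$, so $\int_{y-\theta}^{y+\theta}\xi^v_t$ has second moment at most $Cb^2$. Since $\int_{y-\theta}^{y+\theta}S_tv_0\ge2c_0\theta$, we get
\[
P\Bigl(\int_{y-\theta}^{y+\theta}v_t<c_0\theta,\ \sigma>1\Bigr)\le Cb^2\theta^{-2}\le C\eta^{1/10}.
\]
Together with \eqref{sigma} and \eqref{usmall}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_ext}]
By \eqref{scaling} we may assume that the box is $(0,0,1)$ and is $\eta$-thin. We may also assume that $\eta$ is small. Put $\eta_n=\eta^{(3/2)^n}$ and $\theta_n=\eta_n^{1/200}$.

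We construct a deterministic tree of boxes with root $(0,0,1)$. A box $(s,y,\ell)$ of generation $n$ has at most $C\theta_n^{-3}$ children $(s',y',\theta_n\ell)$. They satisfy $s'\in[s+\ell^2/4,s+\ell^2]$ and $|y'-y|\le\ell$, and their targets cover the target of the parent.

The common scale $\ell_n$ of generation $n$ satisfies $\gamma\ell_n\ge\eta_n^{1/10}$, by induction, since $\theta_n\eta_n^{1/10}\ge\eta_{n+1}^{1/10}$. So Lemma~\ref{lem_step} applies: the probability that a given box of generation $n$ is $\eta_n$-thin while a given child is not $\eta_{n+1}$-thin is at most $C\eta_n^{1/10}$. Generation $n+1$ has at most
\[
C^{n+1}\prod_{j\le n}\theta_j^{-3}\le C^{n+1}\eta_n^{-9/200}
\]
boxes. Hence, except with probability $\sum_nC^{n+2}\eta_n^{11/200}\le C\eta^{1/20}$, every box of every generation $n$ is $\eta_n$-thin.

On this event, a point $(t,x)$ in the target of the root lies in the target of some box $(s_n,y_n,\ell_n)$ of each generation. The average of $u_{s_n}$ over $[y_n-\ell_n,y_n+\ell_n]$ is at most $e\eta_n$ times that of $v_{s_n}$. Letting $n\to\infty$ and using continuity, we get $u_t(x)=0$.
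\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_speed}]
By scaling and symmetry it suffices to treat $R_t$, with $T=1$ and $\gamma\ge1$. For a large integer $n$, put $\ell=1/n$ and $\eps=e^{-n^2/24}$. Cover $[1/2,1]\times[n,n+1]$ by the targets of at most $Cn^3$ boxes $(s,y,\ell)$ with $s\in[1/4,1]$ and $y\in[n,n+1]$. For each of these, splitting the integral at $n/2$ gives
\[
E\,\ell^{-1}\!\int u_s(x)e^{-|x-y|/\ell}\,dx\le2e^{-n^2/8}+e^{-n^2/2}\le3\eps^3.
\]
By Markov's inequality and Lemma~\ref{lem_cone}(b), except with probability $C\eps$ this random variable is at most $\eps^2$ and $\ell^{-1}\int_{y-\ell}^{y+\ell}(u_s+v_s)\ge2\eps$. The box is then $\eps$-thin.

For large $n$ we have $\gamma\ell\ge\eps^{1/10}$. So by Proposition~\ref{prop_ext}, $u$ vanishes on $[1/2,1]\times[n,n+1]$ except with probability $Cn^3\eps^{1/20}$. Summing over $n$ gives the first assertion. The second follows from the Borel--Cantelli lemma along $T=2^k$.
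\end{proof}

\section{The Spatial Derivative and Inversions}\label{sec_inv}

Define
\[
k_\tau(d)=\frac{d_+}{\tau}\,p_{2\tau}(d),\qquad
\cW_t(\tau)=\iint k_\tau(x-y)u_t(x)v_t(y)\,dx\,dy.
\]
Thus $\cW_s(\tau)$ is the negative contribution to \eqref{wronskian}. For a pair of functions $(f,g)$, also put
\[
\cI(f,g)=\iint(x-y)_+f(x)g(y)\,dx\,dy.
\]

\begin{proposition}\label{prop_inv}
Suppose that $u_0$ vanishes on a right half-line and $v_0$ on a left half-line. Then for all $t,\tau,\lambda>0$,
\[
E\bigl(\cW_t(\tau);\ \Lambda([0,t]\times\R)\le\lambda\bigr)\le t^{-3/2}\,\cI(u_0,v_0)+\tau^{-3/2}\lambda/\gamma.
\]
\end{proposition}

\begin{proof}
For smooth compactly supported $\Gamma_s(x,y)$, It\^o's product formula shows that
\begin{equation}\label{product}
\la u_s\otimes v_s,\Gamma_s\ra-\int_0^s\la u_r\otimes v_r,(\partial_r+\tfrac12\Delta)\Gamma_r\ra\,dr-\rho\int_0^s\!\!\int\Gamma_r(x,x)\,\Lambda(dr,dx)
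\end{equation}
is a martingale. Put $\tau_s=\tau+t-s$ for $s\le t$. We may take $\Gamma_s(x,y)=(k_{\tau_s}*p_\eps)(x-y)$ in \eqref{product}. Indeed, this function and its derivatives have Gaussian decay in $x-y$, while the moments of $u_s(x)$ have Gaussian decay as $x\to+\infty$ and those of $v_s(y)$ as $y\to-\infty$. Spatial cutoffs can therefore be removed in $L^1$.

On $(0,\infty)$ we have $k_\tau=-2p_{2\tau}'$, which solves the heat equation because it is a spatial derivative of a solution. Also $k_\tau(0)=0$ and $k_\tau'(0+)=(4\pi)^{-1/2}\tau^{-3/2}$. Hence, as distributions,
\[
k_\tau''-\partial_\tau k_\tau=(4\pi)^{-1/2}\tau^{-3/2}\delta_0,
\]
and so $(\partial_s+\frac12\Delta)\Gamma_s=(4\pi)^{-1/2}\tau_s^{-3/2}p_\eps(x-y)$.

Now let $\eps\downarrow0$. The last term of \eqref{product} tends to zero, since $k_\tau(0)=0$. The other terms converge in $L^1$, by the continuity of $u,v$ and the moment bounds. We conclude that
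\[
\cW_s(\tau_s)-\frac1{\gamma\sqrt{4\pi}}\int_0^s\tau_r^{-3/2}\,\Lambda(dr,\R),\qquad s\le t,
\]
is a martingale. Its initial value is at most $t^{-3/2}\cI(u_0,v_0)$. Stop it when $\Lambda([0,s]\times\R)$ first exceeds $\lambda$, take expectations, and use $\cW\ge0$ and $\tau_r\ge\tau$.
\end{proof}

\noindent\textbf{Remark.} In the variable $\xi=d/\sqrt{2\tau}$, the kernel $k_\tau$ is a multiple of $\tau^{-1}\xi_+e^{-\xi^2/2}$. The function $\xi$ is the lead eigenfunction of the Ornstein--Uhlenbeck generator killed at $0$, and is the counterpart here of $-e^{x^2/2}G'(x)$ in \cite{HP}. Its eigenvalue accounts for the slope $\tau^{-3/2}$ of $k_\tau$ at the origin, which will provide the gain in Step~5 below.

\section{Proofs of Theorems~\ref{thm_width} and \ref{thm_law}}\label{sec_main}

Let $\kappa=10^{-5}$. We say that a pair $(f,g)\in\cB^2$ is \emph{$\gamma$-ordered} if, with $K=\gamma^{10\kappa}$,
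\begin{itemize}
\item[(O1)] $f=0$ on $(1,\infty)$ and $g=0$ on $(-\infty,-1)$;
\item[(O2)] $K^{-1}e^{-|x|/4}\le\int_x^{x+1}(f+g)\le Ke^{|x|/4}$ for all $x\in\R$;
\item[(O3)] $\cI(f,g)\le\gamma^{-1/2}$.
\end{itemize}
The pair \eqref{Heav} is $\gamma$-ordered for every $\gamma\ge1$. The next result shows that this property passes from one scale to the next.

\begin{proposition}\label{prop_scale}
There is a $\gamma_*=\gamma_*(\rho)$ with the following property. Let $\gamma\ge\gamma_*$, $\theta=\gamma^{-\kappa}$ and $t\in[3/4,1]$, and suppose that $(u_0,v_0)$ is $\gamma$-ordered. Then there are $\cF_t$-measurable random variables $x_*\in\R$ and $A>0$ such that, with probability at least $1-C\theta$, the pair
\[
(f,g)=A^{-1}(u_t,v_t)(x_*+\theta\,\cdot\,)
\]
is $\gamma\theta$-ordered.
\end{proposition}

\begin{proof}
With $K=\gamma^{10\kappa}$, we have $\gamma=K^{10000}$ and $\theta=K^{-1/10}$. Put
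\[
r=K^{-50},\qquad w=K^{-25},\qquad D=\lceil40\log K\rceil,\qquad s=t-r^2.
\]
Throughout the proof $\gamma$ is large, and in particular $s\ge1/2$. Let $a_\tau=S_\tau(u_0+v_0)$. By (O2),
\begin{equation}\label{abounds}
cK^{-1}e^{-|x|/4}\le a_\tau(x)\le CKe^{|x|/4}\quad\text{for }\tau\in[1/2,1].
\end{equation}
In particular $a_\tau\ge cK^{-11}$ on $[-D,D]$. In Steps 1--4 we discard events of total probability at most $C/K$.

\smallskip
\emph{Step 1: collisions and inversions.}
By (O1) and (O2), $\la u_0,e^x\wedge1\ra\le CK$. Apply Lemma~\ref{lem_tail} with $b=K^2$, and apply its mirror image to $v$. Except with probability $C/K$,
\begin{equation}\label{masses}
\la u_s,e^x\wedge1\ra\le K^2,\qquad\la v_s,e^{-x}\wedge1\ra\le K^2,\qquad\Lambda([0,1]\times\R)\le2K^4.
\end{equation}
Since $r^{-3}K^4\le\gamma^{1/2}$, Proposition~\ref{prop_inv}, (O3) and Markov's inequality show that, except with probability $C/K$,
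\begin{equation}\label{Wbounds}
\cW_s(r^2)\le K\gamma^{-1/2}\quad\text{and}\quad\cW_t(w^2)\le K\gamma^{-1/2}.
\end{equation}

\smallskip
\emph{Step 2: extinction far from the origin.}
For an integer $n\ge D$, (O1) and (O2) give
\[
\la u_0,e^{-|\cdot-n|}\ra\le CKe^{-n},\qquad \int_{n-1}^{n+1}v_0\ge K^{-1}e^{-n/4}.
\]
So the box $(0,n,1)$ is $CK^2e^{-3n/4}$-thin. We have $\sum_{n\ge D}(K^2e^{-3n/4})^{1/20}\le C/K$. Hence by Proposition~\ref{prop_ext} and symmetry, except with probability $C/K$,
\begin{equation}\label{far}
u=0\text{ on }[1/2,1]\times[D-1,\infty),\qquad v=0\text{ on }[1/2,1]\times(-\infty,-D+1].
\end{equation}

\smallskip
\emph{Step 3: approximate ordering at time $s$.}
Consider the cells $J_i=[ir,(i+1)r]$ contained in $[-D,D]$. Let $\bar u_i$ and $\bar v_i$ be the averages of $u_s$ and $v_s$ over $J_i$. By Lemma~\ref{lem_cone}(b) and \eqref{abounds},
\begin{equation}\label{cells}
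\bar u_i+\bar v_i\ge r^2\quad\text{for every cell},
\end{equation}
except with probability $CDr^{-1}\cdot r^2K^{11}\le C/K$.

If $j-i\in\{2,3\}$, then $k_{r^2}(x-y)\ge cr^{-2}$ for $x\in J_j$ and $y\in J_i$. So \eqref{Wbounds} gives
\begin{equation}\label{pairs}
\bar u_j\bar v_i\le CK\gamma^{-1/2}\le\tfrac12r^2\gamma^{-1/3}\quad\text{whenever }j-i\in\{2,3\}.
\end{equation}
Let $i_*$ be the least index with $\bar v_{i_*}\ge r^2/2$. It exists by \eqref{far} and \eqref{cells}. Put $x_*=i_*r$.

If $\bar v_i\ge r^2/2$, then \eqref{pairs} and \eqref{cells} imply that $\bar u_j\le\gamma^{-1/3}$ and $\bar v_j\ge r^2/2$ for $j=i+2$ and $j=i+3$. By induction,
\begin{equation}\label{right}
\bar u_j\le\gamma^{-1/3}\ \text{ and }\ \bar v_j\ge r^2/2\quad\text{for all cells to the right of }x_*+2r.
\end{equation}
If $i\le i_*-3$, then $\bar u_{i+2}\ge r^2/2$ by \eqref{cells} and the choice of $i_*$. Using \eqref{pairs} and \eqref{cells} again,
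\begin{equation}\label{left}
\bar v_i\le\gamma^{-1/3}\ \text{ and }\ \bar u_i\ge r^2/2\quad\text{for all cells to the left of }x_*-2r.
\end{equation}

\smallskip
\emph{Step 4: exact ordering at time $t$.}
Let $y\in r\Z\cap[x_*+w,D]$. For $x\le x_*+2r$ we have $e^{-|x-y|/r}\le e^{-w/(2r)}e^D(e^x\wedge1)$. By \eqref{masses}, \eqref{far} and \eqref{right},
\[
\int u_s(x)e^{-|x-y|/r}\,dx\le e^{-w/(2r)}e^DK^2+Cr\gamma^{-1/3}\le Cr\gamma^{-1/3},
\qquad\int_{y-r}^{y+r}v_s\ge r^3/2.
\]
So the box $(s,y,r)$ is $\gamma^{-1/4}$-thin. Its target contains $\{t\}\times[y-r,y+r]$.

Apply Proposition~\ref{prop_ext} to each of the deterministic boxes $(s,y,r)$ with $y\in r\Z\cap[-D,D]$. The probability that one of them is $\gamma^{-1/4}$-thin while $u$ does not vanish on its target is at most
\[
CDr^{-1}\gamma^{-1/80}=CDK^{-75}\le C/K.
\]
The same argument applies to $v$, with \eqref{left} in place of \eqref{right}. In view of \eqref{far}, we may therefore assume that
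\begin{equation}\label{exact}
u_t=0\text{ on }[x_*+w,\infty),\qquad v_t=0\text{ on }(-\infty,x_*-w].
\end{equation}
Since $w\le\theta$, this gives (O1) for $(f,g)$.

\smallskip
\emph{Step 5: the new bound on inversions.}
Set $A=a_t(x_*)$, so that $A\ge cK^{-11}$. By \eqref{exact}, only pairs with $0<x-y\le2w$ contribute to $\cI(u_t,v_t)$. For $0\le d\le2w$ we have $d\le Cw^3k_{w^2}(d)$. Hence by \eqref{Wbounds},
\[
\cI(f,g)=\frac{\cI(u_t,v_t)}{\theta^3A^2}\le\frac{Cw^3\,\cW_t(w^2)}{\theta^3A^2}\le CK^{-75+1+0.3+22}\gamma^{-1/2}\le(\gamma\theta)^{-1/2}.
\]
This is (O3).

\smallskip
\emph{Step 6: the new bound on the total density.}
We first claim that
\begin{equation}\label{loglip}
|\log a_t(y)-\log A|\le CD^2|y-x_*|\quad\text{for all }y\in\R.
\end{equation}
For $|y-x_*|\ge1$ this follows from \eqref{abounds}. The function $\log a_t(y)+y^2/(2t)$ is the logarithm of a Laplace transform, and so is convex. By \eqref{abounds} its absolute value is at most $CD^2$ on $[-D-2,D+2]$. It is therefore $CD^2$-Lipschitz on $[-D-1,D+1]$, and the claim follows.

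For $i\in\Z$, let $H_i=[i\theta/2,(i+1)\theta/2]$ and $B_i=\theta^{-2}(1+|i|\theta)^2$. By Lemma~\ref{lem_cone}(b), except with probability $C\sum_iB_i^{-1}\le C\theta$,
\begin{equation}\label{Hi}
B_i^{-1}\int_{H_i}a_t\le\int_{H_i}(u_t+v_t)\le B_i\int_{H_i}a_t\quad\text{for all }i.
\end{equation}
For any $x\in\R$, the interval $x_*+\theta[x,x+1]$ contains one of the $H_i$ and is covered by three of them. For these indices $B_i\le C\theta^{-2}D^2e^{|x|/8}$. By \eqref{loglip}, $|\log(a_t/A)|\le(|x|+2)/8$ on the corresponding intervals.

It follows from \eqref{Hi} that both $\int_x^{x+1}(f+g)$ and its reciprocal are at most $C\theta^{-2}D^2e^{|x|/4}$. Since $C\theta^{-2}D^2\le(\gamma\theta)^{10\kappa}$, this is (O2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_width}]
By Lemma~\ref{lem_cone}(a), almost surely $u_t+v_t$ has positive integral over every interval with rational endpoints. Hence $L_t\le R_t$.

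By scaling we may take $\gamma=1$. We first show that, for some $y_*=y_*(\rho)$,
\begin{equation}\label{mainbound}
P(R_t-L_t>2y)\le Cy^{-\kappa}\quad\text{whenever }y_*\le y\le\sqrt t.
\end{equation}
Choose $y_*\ge\gamma_*$ with $y_*^{\kappa^2}\ge2$. Define $\ell_0=\sqrt t$, $\ell_{j+1}=\ell_j^{1-\kappa}$ and $t_j=t-\ell_j^2$. Let $n$ be the last index with $\ell_n\ge y$.

We look for $\cF_{t_j}$-measurable $x_j$ and $A_j$ such that
\begin{equation}\label{induct}
A_j^{-1}(u_{t_j},v_{t_j})(x_j+\ell_j\,\cdot\,)\quad\text{is $\ell_j$-ordered}.
\end{equation}
For $j=0$ we may take $x_0=0$ and $A_0=1$. Suppose that \eqref{induct} holds for some $j<n$. By \eqref{scaling}, the process rescaled in this way has rate $\ell_j$, and $t_{j+1}$ corresponds to the rescaled time $1-\ell_j^{-2\kappa}\in[3/4,1]$. Proposition~\ref{prop_scale} shows that \eqref{induct} holds for $j+1$ with conditional probability at least $1-C\ell_j^{-\kappa}$.

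If \eqref{induct} holds for $j=n$, apply the proposition once more, now at the rescaled time $1$. By (O1), with conditional probability at least $1-C\ell_n^{-\kappa}$, we have $R_t-L_t\le2\ell_{n+1}<2y$. The terms $\ell_j^{-\kappa}$, $j\le n$, at least double at each step, so the total probability of failure is at most $C\ell_n^{-\kappa}\le Cy^{-\kappa}$. This proves \eqref{mainbound}.

Now let $t\ge1$ and let $y$ be large. If $t\ge y$, apply \eqref{mainbound} with $\sqrt y$ in place of $y$ to get $P(R_t-L_t>y)\le Cy^{-\kappa/2}$. If $t\le y$, Theorem~\ref{thm_speed} gives $P(R_t-L_t>y)\le Ce^{-cy}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_law}]
Take $f=1_{[x\sqrt t,\,x\sqrt t+h]}$ in \eqref{MN}, and let $z=M+e^{i\alpha}N$. If $R_t\le x\sqrt t$, then $\arg z_t=\alpha$. If $L_t\ge x\sqrt t+h$, then $\arg z_t=0$. By Lemma~\ref{lem_cone}(a),
\[
P(R_t\le x\sqrt t)\le\alpha^{-1}E\arg z_t=\alpha^{-1}\arg z_0\le P(L_t<x\sqrt t+h).
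\]
Letting $h\downarrow0$ gives \eqref{sandwich}. By Theorem~\ref{thm_width}, $(R_t-L_t)/\sqrt t\to0$ in probability. As $F$ is a continuous distribution function, the convergence in law follows.
\end{proof}

\section{The Scaling Limit}\label{sec_limit}

By \eqref{scaling}, Theorem~\ref{thm_limit} concerns the limit as $\gamma\to\infty$ of the solution $X=(u,v)$ started from \eqref{Heav}. For pairs of non-negative functions, define the symmetric form
\[
B\bigl((u,v),(f,g)\bigr)=-\sqrt{1-\rho}\,\la u+v,f+g\ra+i\sqrt{1+\rho}\,\la u-v,f-g\ra.
\]
If $\mathbf f=(f,g)$ is a pair of non-negative functions in $C_c^\infty((0,\infty)\times\R)$, put
\[
\Psi_\gamma(\mathbf f)=E\exp\int_0^\infty B(X_s,\mathbf f_s)\,ds.
\]
These mixed Laplace--Fourier transforms determine the law of a pair of random measures (see \cite{DP,My}). We compare two different branching rates by self-duality. An exponential damping factor, and an average over space-time translations, replace the uniform second moment bounds which are missing when $\rho\ge0$.

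\begin{proposition}\label{prop_cauchy}
For each $\mathbf f$, $\Psi_\gamma(\mathbf f)$ converges as $\gamma\to\infty$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\mathbf f$, but not on the branching rates. Extend $\mathbf f$ by zero to negative times, and choose $T$ so that $\mathbf f_s=0$ for $s\ge T$.

Let $\tilde X=(\tilde u,\tilde v)$ be a non-negative solution of \eqref{SPDE}, independent of $X$, with rate $\tilde\gamma$, zero initial condition, and the additional drift $\mathbf f_{T-s}$ at time $s$. The usual approximation by Lipschitz coefficients, as in \cite{S}, gives such a solution, with moments decaying in space faster than any exponential. Let $\tilde\Lambda$ be its collision measure. On $[0,T+1]\times\R$,
\begin{equation}\label{means}
E(u+v)=1,\qquad E(\tilde u+\tilde v)\le C.
\end{equation}

For $s\le T+1$, define non-negative martingales by
\begin{align*}
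Y_s&=\la u_s,S_{T+1-s}(e^x\wedge1)\ra+\la v_s,S_{T+1-s}(e^{-x}\wedge1)\ra,\\
\tilde Y_s&=\la\tilde u_s+\tilde v_s,1\ra+\int_s^\infty\la f_{T-r}+g_{T-r},1\ra\,dr.
\end{align*}
Since $|\rho|<1$, $d[Y]_s$ is comparable to $\Lambda(ds,\R)$, and $d[\tilde Y]_s$ is comparable to $\tilde\Lambda(ds,\R)$.

By Lemma~\ref{lem_cone}(c), the $L^q$ norm of $\int_n^{n+1}u_{T+1}$ is at most $C(\int_n^{n+1}S_{T+1}u_0)^{1/q}$, and similarly for $v$. Minkowski's inequality then gives $EY_{T+1}^q\le C$. The same lemma, applied to the two components of $\tilde Y$, gives $E\tilde Y_{T+1}^q\le C$.

For $\delta\in(0,1)$ and $s\in[0,T+1]$, set
\[
h(s,x)=\gamma E\bigl(e^{-\delta Y_s}u_s(x)v_s(x)\bigr),\qquad
\tilde h(s,x)=\tilde\gamma E\bigl(e^{-\delta\tilde Y_s}\tilde u_s(x)\tilde v_s(x)\bigr).
\]
By It\^o's formula,
\[
\frac{\delta^2}2E\int_0^{T+1}e^{-\delta Y}d[Y]=Ee^{-\delta Y_{T+1}}-e^{-\delta Y_0}\le E\bigl(e^{-\delta Y_{T+1}}-1+\delta Y_{T+1}\bigr)\le C\delta^q,
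\]
and the same holds for $\tilde Y$. Thus
\begin{equation}\label{hbound}
\|h\|_{L^1}+\|\tilde h\|_{L^1}\le C\delta^{q-2}.
\end{equation}

Let $\eps\in(0,1)$ and $(a,b)\in[0,\eps]^2$. Define
\[
H(s,s')=E\exp\Bigl(\int_0^sB\bigl(X_r,\mathbf f_{r-a}(\cdot-b)\bigr)dr+B\bigl(X_s,\tilde X_{s'}(\cdot-b)\bigr)-\delta Y_s-\delta\tilde Y_{s'}\Bigr).
\]
To compare $H(T+a,0)$ with $H(0,T+a)$, replace $\tilde X_{s'}$ in the second term by $S_\tau\tilde X_{s'}$. Apply It\^o's formula in each time variable, integrate along $s+s'=T+a$ as in Lemma~4.4.10 of \cite{EK}, and let $\tau\downarrow0$. The moment bounds at fixed $\gamma$ and $\tilde\gamma$ justify these steps. The terms that arise are as follows.
\begin{itemize}
\item The two Laplacian terms cancel, by the symmetry of $\Delta$.
\item The derivative of the time integral cancels the additional drift of $\tilde X$.
\item The quadratic variation of $B$ in the first time variable contributes $4(1-\rho^2)\int\tilde u\tilde v\,d\Lambda$ times the exponential.
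\item The terms involving $Y$ are bounded by $C\int(\delta^2+\delta(\tilde u+\tilde v))\,d\Lambda$ times the modulus of the exponential.
\item The second time variable gives terms of the last two kinds, with $X$ and $\tilde X$ exchanged.
\end{itemize}
The exponential has modulus at most $e^{-\delta Y_s-\delta\tilde Y_{s'}}$. By independence, \eqref{means} and \eqref{hbound}, for almost every $(a,b)$,
\[
|H(T+a,0)-H(0,T+a)|\le C\delta^{q-1}+C\Bigl(\frac1\gamma+\frac1{\tilde\gamma}\Bigr)\int_0^{T+a}\!\!\!\int h(s,x)\,\tilde h(T+a-s,x-b)\,dx\,ds.
\]
The average of the double integral over $(a,b)\in[0,\eps]^2$ is at most $\eps^{-2}\|h\|_{L^1}\|\tilde h\|_{L^1}$.

By \eqref{means} and the bounds on $EY$ and $E\tilde Y$, we have $|H(T+a,0)-\Psi_\gamma(\mathbf f)|\le C(\delta+\eps)$. On the other hand, $H(0,T+a)$ does not depend on $\gamma$. Hence for $\gamma,\gamma'\ge\tilde\gamma$,
\[
|\Psi_\gamma(\mathbf f)-\Psi_{\gamma'}(\mathbf f)|\le C\bigl(\eps+\delta^{q-1}+\eps^{-2}\delta^{2q-4}/\tilde\gamma\bigr).
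\]
Let $\tilde\gamma\to\infty$, and then let $\eps,\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_limit}]
For $f\in C_c^2(\R)$, the process $\la u^n_t,f\ra$ is the sum of a martingale and a drift whose expected variation on $[0,T]$ is at most $T\|f''\|_{L^1}$. Its first absolute moment is at most $\|f\|_{L^1}$. The same is true for $v^n$. By the criterion of \cite{MZ}, applied to a countable family of test functions, $(u^n,v^n)$ is tight for convergence in measure.

By Lemma~\ref{lem_cone}(c), the mass of each bounded interval is bounded in $L^q$, uniformly in $n$ and $t$. So space-time integrals pass to the limit. By Proposition~\ref{prop_cauchy}, all limit points have the same transforms. Hence $(u^n,v^n)$ converges in law to some $(\mu,\nu)$ whose law does not depend on $\gamma$.

Use the Skorokhod representation. Every subsequence then has a further subsequence along which, for almost every $(t,\omega)$,
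\[
(u^n_t,v^n_t)\to(\mu_t,\nu_t)\quad\text{and}\quad R^n_t-L^n_t\to0.
\]
The second limit comes from Theorem~\ref{thm_width}. Along this subsequence, vague convergence gives
\begin{equation}\label{chain}
\sup\mathrm{supp}\,\mu_t\le\liminf R^n_t\le\limsup R^n_t=\limsup L^n_t\le\inf\mathrm{supp}\,\nu_t.
\end{equation}

By Lemma~\ref{lem_cone}(b) and Fatou's lemma, for almost every $t$ and each compact interval $J$,
\[
P\bigl((\mu_t+\nu_t)(J)<\eps|J|\bigr)\le C\eps.
\]
So $\mu_t+\nu_t$ has full support for almost every $(t,\omega)$. All the terms in \eqref{chain} therefore have a common value $I_t$, which is finite by Theorem~\ref{thm_law}. The supports of $\mu_t$ and $\nu_t$ are then $(-\infty,I_t]$ and $[I_t,\infty)$. As the subsequence was arbitrary, $L^n$ and $R^n$ converge to $I$ in measure, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDE} J. Blath, L. D\"oring and A. Etheridge. On the moments and the interface of the symbiotic branching model. \emph{Ann. Probab.} 39 (2011), 252--290.

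\bibitem{BHO} J. Blath, M. Hammer and M. Ortgiese. The scaling limit of the interface of the continuous-space symbiotic branching model. \emph{Ann. Probab.} 44 (2016), 807--866.

\bibitem{CD} J. T. Cox and R. Durrett. Hybrid zones and voter model interfaces. \emph{Bernoulli} 1 (1995), 343--370.

\bibitem{DP} D. A. Dawson and E. A. Perkins. Long-time behavior and coexistence in a mutually catalytic branching model. \emph{Ann. Probab.} 26 (1998), 1088--1138.

\bibitem{EF} A. M. Etheridge and K. Fleischmann. Compact interface property for symbiotic branching. \emph{Stochastic Process. Appl.} 114 (2004), 127--160.

\bibitem{EK} S. N. Ethier and T. G. Kurtz. \emph{Markov Processes: Characterization and Convergence.} Wiley, 1986.

\bibitem{HO} M. Hammer and M. Ortgiese. The infinite rate symbiotic branching model: from discrete to continuous space. Preprint, 2015.

\bibitem{HP} T. Hughes and E. Perkins. On the boundary of the zero set of super-Brownian motion and its local time. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 55 (2019), 2395--2422. (Numbering as in the arXiv version of February 2018.)

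\bibitem{K} N. V. Krylov. On a result of C. Mueller and E. Perkins. \emph{Probab. Theory Related Fields} 108 (1997), 543--557.

\bibitem{MZ} P.-A. Meyer and W. A. Zheng. Tightness criteria for laws of semimartingales. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 20 (1984), 353--372.

\bibitem{MT} C. Mueller and R. Tribe. Finite width for a random stationary interface. \emph{Electron. J. Probab.} 2 (1997), no. 7, 1--27.

\bibitem{My} L. Mytnik. Uniqueness for a mutually catalytic branching model. \emph{Probab. Theory Related Fields} 112 (1998), 245--253.

\bibitem{S} T. Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \emph{Canad. J. Math.} 46 (1994), 415--437.

\bibitem{T} R. Tribe. Large time behavior of interface solutions to the heat equation with Fisher--Wright white noise. \emph{Probab. Theory Related Fields} 102 (1995), 289--311.

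\end{thebibliography}
\end{document}
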